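\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{fullpage,amssymb,amsthm,enumerate}

\newcommand{\mb}{\mathbf}
\newcommand{\mr}{\mathrm}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathsf D}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\Ts}{\textsc{tseitin}}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\main}{main}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Ex}{\mathbb E}
\DeclareMathOperator{\Prob}{\mathbb P}

\newtheorem{thm}{Theorem}
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{restA}{Theorem \ref{thm:grid} (restated)}
\newtheorem*{restB}{Theorem \ref{thm:tw} (restated)}
\newtheorem*{restC}{Theorem \ref{thm:tail} (moment form)}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{The Depth of Polynomial-Size Frege Refutations of Tseitin Formulas}
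\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every depth $d$ Frege refutation of the Tseitin formula on the $n\times n$ grid has size $2^{\Omega(d(n^{1/(3d+3)}-1))}$. Refutations of polynomial size therefore need depth $\Omega(\log n)$, which is optimal. The best previous depth bound for any family of formulas was $\Omega(\log n/\log\log n)$, due to H{\aa}stad (2017). The proof gives each subformula its own stopping time in a sequence of random restrictions, as Rossman (2015) did for formulas computing parity. It rests on a new switching lemma for the grid whose failure probability does not depend on $n$.
\end{abstract}

\section{Introduction}

A {\em Frege refutation} derives a contradiction from the clauses of a CNF by finitely many sound rules. Its {\em size} is the total number of symbols, and its {\em depth} is the largest depth of a line, viewed as a formula with unbounded fan-in. For a connected graph $G$, the CNF $\Ts(G)$ has one variable per edge and prescribes the parity of the edges at each vertex. The prescribed parities have odd sum, so it is unsatisfiable.

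Superpolynomial lower bounds for Frege refutations were proved first for constant depth \cite{Ajtai}, then for depth $\Omega(\log\log n)$ \cite{KPW,PBI,UF,BenSasson}, and then for depth $o(\sqrt{\log n})$ \cite{PRST}. The following results reach depth $\Omega(\log n/\log\log n)$.

\begin{thm}[H{\aa}stad \cite{Hastad}, H{\aa}stad and Risse \cite{HR}]\label{thm:hr}
For $d=O(\log n/\log\log n)$, depth $d$ refutations of the Tseitin formula on the $n\times n$ torus have size $\exp(n^{1/d}/(\log n)^{O(1)})$.
\end{thm}

\begin{thm}[Galesi, Itsykson, Riazanov and Sofronova \cite{GIRS}]\label{thm:girs}
For some $c>0$ and all $d<c\log n/\log\log n$, depth $d$ refutations of $\Ts(G)$ for an $n$-vertex graph $G$ have size $2^{\tw(G)^{\Omega(1/d)}}$, where $\tw(G)$ is the treewidth.
\end{thm}

Tseitin formulas on graphs of bounded degree have polynomial-size refutations \cite{Urquhart}, and depth $O(\log n)$ suffices for these. The depths in between have remained open, both for Tseitin formulas and for every other family. We settle them with two bounds that hold for all $d\ge1$.

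\begin{thm}\label{thm:grid}
If $G$ has the $n\times n$ grid as a minor, then depth $d$ refutations of $\Ts(G)$ have size $2^{\Omega(d(n^{1/(3d+3)}-1))}$.
\end{thm}

\begin{thm}\label{thm:tw}
For some $c>0$ and every $G$, depth $d$ refutations of $\Ts(G)$ have size $2^{\Omega(d(\tw(G)^{c/d}-1))}$.
\end{thm}

The bound of Theorem \ref{thm:grid} is $n^{\omega(1)}$ whenever $d=o(\log n)$. It should be compared with the following folklore upper bound (cf.\ \cite{Urquhart,GIRS}).

\begin{fact}\label{fact:upper}
Let $G$ have bounded degree and $M$ edges, let $1\le g\le\log M$, and let $b=\lceil M^{1/g}\rceil$. Then $\Ts(G)$ has a refutation of depth $O(g)$ and size $M^{O(1)}2^{O(gb)}$, with $M^{O(1)}2^{O(b)}$ distinct subformulas.
\end{fact}

So for all $d$ between a constant and $\log n$, the smallest depth $d$ refutation on the grid has size $2^{\Theta(d\,n^{\Theta(1/d)})}$, and polynomial size is first reached at depth $\Theta(\log n)$. No other family can do asymptotically better without a superpolynomial lower bound for unrestricted Frege systems, since polynomial-size Frege refutations can be balanced to depth $O(\log n)$ (see \cite{Krajicek}). We note that Theorem \ref{thm:hr} has the better top exponent and remains the stronger bound for small $d$. The gain in Theorem \ref{thm:grid} is the factor $d$ and the absence of logarithmic losses.

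Earlier proofs remove one layer of all formulas at a time. A union bound over a refutation of size $S$ then forces each round to shrink the grid by a factor of at least $\log S$. Rossman \cite{Rossman} avoided the same loss for formulas computing parity. He lets the random restriction evolve in time, and he switches each subformula at a stopping time determined by how far its children have actually simplified. We take this idea from him. It requires a switching lemma in which a DNF of constant width is handled by shrinking the grid by a constant factor. The lemmas of \cite{Hastad,HR} lose powers of $\log n$, so most of our work goes into a new one.

Our restrictions embed a coarse grid in a fine one along random paths, as in \cite{Hastad} (see also \cite{PRST}). We analyze them by Razborov's decoding argument \cite{Razborov}, in the form of Kelley \cite{Kelley} and Lyu \cite{Lyu}, where the decoder holds a total assignment that is independent of the live variables. Three new points make this work for a contradiction. First, the total assignment violates a single vertex, placed far from everything the decoder needs. Second, the decoder changes the assignment only by flipping faces of the coarse grid, so each variable it finds costs a constant amount of advice. Third, the resulting decision tree is too deep, but its queries lie in a few small boxes, and further restriction reduces each box to a constant number of edges.

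Definitions are in \S\ref{sec:prelims}, and the switching lemma is in \S\ref{sec:switch}. The stopping times are introduced in \S\ref{sec:process} and bounded in \S\ref{sec:tail}. Theorems \ref{thm:grid} and \ref{thm:tw} follow in \S\ref{sec:tseitin}. In \S\ref{sec:vs} we prove Fact \ref{fact:upper} and separate refutations made of formulas from refutations made of circuits.

\section{Preliminaries}\label{sec:prelims}

Assignments are added over $\mathbb F_2$, and sets are identified with their indicator vectors. We write $\log$ for $\log_2$.

\subsection{Formulas and refutations}

Formulas are built from {\em atoms} (variables and the constant $0$) by $\neg$ and binary $\vee$. We treat $\wedge$ as an abbreviation. A {\em gate} is an atom or a formula with outermost connective $\vee$ (a {\em disjunction}). The set of {\em disjuncts} of a formula is given by
\[
 \dis(\Phi\vee\Psi)=\dis(\Phi)\cup\dis(\Psi),\qquad \dis(\neg\neg\Phi)=\dis(\Phi),\qquad \dis(\Phi)=\{\Phi\}\text{ otherwise.}
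\]
Each disjunct of a disjunction $\Phi$ is $\Psi$ or $\neg\Psi$ for some gate $\Psi$. These gates are the {\em children} of $\Phi$. Atoms have depth $0$, negation preserves depth, and the depth of a disjunction is one more than the largest depth of a child. (Other usual conventions differ by at most a constant factor.) We write $|\Phi|$ for the number of occurrences of atoms in $\Phi$, so that $\sum_\Psi|\Psi|\le|\Phi|$ over the children $\Psi$.

Fix a Frege system, that is, a finite, sound and implicationally complete set of rule schemes. Implicit constants may depend on it. A refutation of a CNF is a sequence of formulas ending in $0$, in which each line is a clause or follows from earlier lines by an instance of a rule.

\subsection{Grids and consistency}

Let $G$ be a connected graph with a {\em charge} $\chi\in\mathbb F_2^{V(G)}$ of odd weight. For $x\in\mathbb F_2^{E(G)}$, let $(\partial x)(v)$ be the sum of $x$ over the edges at $v$. Then $\Ts(G)$ is the canonical CNF for the equations $\partial x=\chi$. Our results hold for every such $\chi$. A {\em $z$-assignment} is an $x$ that violates the equation at the vertex $z$ and no other. For each $z$, the $z$-assignments form a coset of the cycle space of $G$.

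The grid $\Gamma$ of side $n\ge2$ has vertex set $\{0,\dots,n-1\}^2$. Distances are measured in $\ell_\infty$. A {\em box} of radius $r$ is the set of vertices within distance $r$ of a given vertex. An edge or face is in a box if all its vertices are. If $F$ is a set of fewer than $n$ edges, then some row and some column contain no edge of $F$. All such rows and columns lie in one component of $\Gamma-F$, which we call $\main(F)$. For a partial assignment $\alpha$ we write $|\alpha|=|\dom\alpha|$ and $\main(\alpha)=\main(\dom\alpha)$.

Essentially as in \cite{Hastad}, call $\alpha$ {\em consistent} if $|\alpha|<n$ and $\alpha$ is contained in a $z$-assignment for some $z\in\main(\alpha)$. A union of two assignments that disagree on an edge counts as inconsistent.

\begin{la}\label{la:cons}
Let $\alpha$ be consistent and let $F$ be a set of fewer than $n$ edges.
\begin{enumerate}[\upshape(a)]
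\item For every $z\in\main(\alpha)$, some $z$-assignment contains $\alpha$.
\item Every subset of $\alpha$ is consistent. If $F\supseteq\dom\alpha$, then $\alpha$ has a consistent extension with domain $F$.
\item If no edge of $F$ has an endpoint within distance $|F|$ of $z$, then $z\in\main(F)$.
\end{enumerate}
\end{la}

\begin{proof}
For (a), move the violated vertex by flipping a path in $\main(\alpha)$. Part (b) follows from (a), because $\main(F)$ can only shrink as $F$ grows. For (c), the box of radius $|F|$ around $z$ is connected in $\Gamma-F$ and meets more than $|F|$ rows.
\end{proof}

\subsection{Decision trees}

A {\em DNF} $\T$ on $\Gamma$ is an ordered set of partial assignments, called {\em terms}. Its {\em width} is the largest size of a term. Decision trees query edges, and we identify their branches with partial assignments. A tree {\em decides} $\T$ if
\begin{itemize}
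\item every consistent branch labeled $1$ contains a term of $\T$, and
\item for every consistent branch $\beta$ labeled $0$ and every $T\in\T$, the union $\beta\cup T$ is inconsistent.
\end{itemize}
Let $\D(\T)$ be the least $\ell\in\{0,1,2,\dots\}$ such that a tree of depth at most $36\ell$ decides $\T$.

\subsection{Restrictions}

Fix integers $m\ge2$ and $J\ge0$. For $0\le j\le J$, let $\Gamma^j$ be the grid of side $16^{J-j}m$, with a fixed charge $\chi_j$ of odd weight. We define independent random maps $\varrho_1,\dots,\varrho_J$, where $\varrho_j$ takes assignments on $\Gamma^j$ to assignments on $\Gamma^{j-1}$.

For each vertex $v$ of $\Gamma^j$, choose $r=\omega_j(v)\in\{0,\dots,7\}$ independently and uniformly, and put $\iota(v)=16v+(r,r)$. If $v'=v+(1,0)$ and $r'=\omega_j(v')$, let $P(vv')$ be the path in $\Gamma^{j-1}$ made of straight segments through
\[
 16v+(r,r),\qquad 16v+(8+r,r),\qquad 16v+(8+r,r'),\qquad 16v+(16+r',r').
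\]
For $v'=v+(0,1)$, exchange the two coordinates. These paths are internally disjoint. Indeed, within $16v+\{0,\dots,7\}^2$ they are straight arms leaving $\iota(v)$, and each of the two $8\times8$ squares to its right and above it is used by at most one path. Extend $\iota$ and $P$ linearly. Choose $a$ uniformly among the solutions of $\partial a=\chi_{j-1}+\iota\chi_j$, which exist since the right side has even weight, and set
\[
 \varrho_j(y)=a+Py.
\]

For $i\le j$ and $t=j-i$, let $\varrho_{i,j}=\varrho_{i+1}\circ\dots\circ\varrho_j$. It again has the form $y\mapsto a+Py$, where $(\iota,P)$ now denotes the composed embedding of $\Gamma^j$ in $\Gamma^i$. For a vertex $v$ of $\Gamma^j$, define the {\em block} $B_v=16^tv+\{0,\dots,16^t-1\}^2$. Let $\Omega_v$ be the tuple of all $\omega_{i'}(u)$ with $i<i'\le j$ and $u\in16^{j-i'}v+\{0,\dots,16^{j-i'}-1\}^2$. The tuples $\Omega_v$ are independent.

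An edge $e$ of $\Gamma^i$ is {\em live} if it lies on some path $P(e')$. Its {\em location} $\loc(e)$ is the vertex $v$ whose block contains the left or lower endpoint of $e$. The location is not random.

\begin{la}\label{la:props}
Let $\varrho=\varrho_{i,j}$ and $t=j-i\ge1$.
\begin{enumerate}[\upshape(a)]
\item The vertex $\iota(v)$ lies in $B_v$ and is determined by $\Omega_v$. The path $P(vv')$ lies in $B_v\cup B_{v'}$ and is determined by $\Omega_v$ and $\Omega_{v'}$. In particular, if $e\in P(e')$ then $\loc(e)$ is an endpoint of $e'$.
\item Each edge $e$ is live with probability at most $4^{-t}$. Whether it is live is determined by the $\Omega_v$ with $v$ within distance $1$ of $\loc(e)$.
\item For a fixed $z$-assignment $y$, and conditioned on all $\Omega_v$, the assignment $\varrho(y)$ is uniformly distributed among the $\iota(z)$-assignments.
\end{enumerate}
\end{la}

\begin{proof}
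Part (a) follows by induction on $t$, and it implies the second sentence of (b). For $t=1$, a given edge is live only if $\omega_j$ takes one prescribed value at one of at most two prescribed vertices. This has probability at most $2/8$. For $t>1$, the edge must lie on the path of a unique edge of $\Gamma^{i+1}$, which must in turn be live for the independent map $\varrho_{i+1,j}$. This proves (b). For (c), each step satisfies $\partial\varrho_j(y)+\chi_{j-1}=\iota(\partial y+\chi_j)$, so $\varrho(y)$ is an $\iota(z)$-assignment. It is uniform because the offset of $\varrho_{i+1}$ is uniform on a coset of the cycle space.
\end{proof}

Let $T$ be a partial assignment on $\Gamma^i$. We say that $\varrho$ {\em kills} $T$ if no $y$ has $T\subseteq\varrho(y)$. Otherwise $T\uhr\varrho$ denotes the partial assignment such that $T\subseteq\varrho(y)\iff T\uhr\varrho\subseteq y$. Its domain is the set of edges whose paths meet $\dom T$. A DNF is restricted by deleting the killed terms and restricting the others. For a tree $\tau$, the tree $\tau\uhr\varrho$ runs $\tau$ on $\varrho(y)$ without repeating queries. Its branches are the $\beta\uhr\varrho$ for the branches $\beta$ of $\tau$ that are not killed.

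\begin{la}\label{la:restrict}
If $\tau$ decides $\T$, and the depth of $\tau$ plus the width of $\T$ is less than $m$, then $\tau\uhr\varrho_{i,j}$ decides $\T\uhr\varrho_{i,j}$.
\end{la}

\begin{proof}
Write $\varrho=\varrho_{i,j}$. It suffices to show that if $|\gamma|<m$ and $\gamma\uhr\varrho$ is consistent, then $\gamma$ is consistent. The lemma follows by taking $\gamma=\beta$ for branches labeled $1$, and $\gamma=\beta\cup T$ for branches labeled $0$.

Take $z\in\main(\gamma\uhr\varrho)$ and a $z$-assignment $y\supseteq\gamma\uhr\varrho$. Then $\varrho(y)$ is an $\iota(z)$-assignment containing $\gamma$. The component $\main(\gamma\uhr\varrho)$ contains a whole row. Its image in $\Gamma^i$ is therefore a connected graph that avoids $\dom\gamma$, contains $\iota(z)$, and meets at least $m$ columns. One of these columns has no edge of $\dom\gamma$, so $\iota(z)\in\main(\gamma)$.
\end{proof}

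\section{A switching lemma for the grid}\label{sec:switch}

For an integer $k\ge1$, let
\[
 t(k)=71+\lceil\log_4k\rceil+\lceil\log_{16}(k+4)\rceil .
\]

\begin{la}[Switching Lemma]\label{la:switch}
Let $k,\ell\ge1$ and $s\ge0$ be integers with $m\ge1000k^2\ell$, and let $j=i+t(k)+s\le J$. For every DNF $\T$ on $\Gamma^i$ of width at most $k$,
\[
 \Prob\big[\,\D(\T\uhr\varrho_{i,j})\ge\ell\,\big]\le4^{-(s+1)\ell}.
\]
\end{la}

We deduce this from a version that counts boxes instead of edges.

\begin{la}\label{la:boxes}
Let $k,\ell\ge1$ be integers with $m\ge1000k^2\ell$, let $\varrho=\varrho_{i,j}$ with $t=j-i\ge1$, and let $\T$ be a DNF on $\Gamma^i$ of width at most $k$. Except with probability $(2^{139}k4^{-t})^\ell$, the DNF $\T\uhr\varrho$ is decided by a tree in which each branch is covered by fewer than $\ell$ boxes of radius $k+4$.
\end{la}

A box of radius $k+4$ has at most $2(2k+9)^2\le242k^2$ edges, so such a tree has depth at most $242k^2\ell$.

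\begin{proof}[Proof of Lemma \ref{la:switch} from Lemma \ref{la:boxes}]
Apply Lemma \ref{la:boxes} to the first $71+\lceil\log_4k\rceil+s$ steps. It fails with probability at most $4^{-(s+1)\ell}$. Otherwise, restrict the resulting tree by the remaining $\lceil\log_{16}(k+4)\rceil$ steps. By Lemma \ref{la:restrict}, the restricted tree decides $\T\uhr\varrho_{i,j}$.

The blocks of these remaining steps have side at least $k+4$, so a box of radius $k+4$ meets at most $9$ of them. By Lemma \ref{la:props}(a), it meets the paths of at most $36$ edges of $\Gamma^j$. Hence the restricted tree has depth at most $36(\ell-1)$.
\end{proof}

The rest of this section proves Lemma \ref{la:boxes}. Let $n'\ge m$ be the side of $\Gamma^j$.

\subsection{The canonical tree}

Each edge of $\Gamma^j$ lies on two distinct faces, one of which may be the outer face $\infty$. For a set $W$ of inner faces, let $\delta W$ be the sum of their boundaries. The map $W\mapsto\delta W$ is a bijection onto the cycle space.

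A node of our tree carries a set $A$ of vertices of $\Gamma^j$, called {\em anchors}, and an assignment $\alpha$ to all edges in the boxes of radius $k+4$ around them. Let $Q(A)$ be the set of inner faces in the boxes of radius $5$ around the anchors, so that $|Q(A)|\le100|A|$. Call a face {\em marked} if it belongs to $Q(A)\cup\{\infty\}$.

Let $T$ be a term that is not killed, and put $U=T\uhr\varrho$. A {\em link} of $U$ is a path in the planar dual that uses only edges of $\dom U$, joins two distinct marked faces, and has no marked face in its interior. A link starts in $Q(A)$ at one of its ends and has at most $k$ edges, so $\alpha$ assigns all of its edges. We say that
\begin{itemize}
\item $T$ is {\em blocked} if $U$ and $\alpha$ have different sums along some link;
\item $T$ is {\em active} if it is not killed, $U$ is consistent, and $T$ is not blocked;
\item an edge $e\in\dom T$ is {\em open} if $e\in P(e')$ for an edge $e'$ that lies on an unmarked face.
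\end{itemize}

Start from $A=\emptyset$ and repeat the following {\em stage}. If $\alpha$ is inconsistent or no term is active, output $0$. Otherwise let $T$ be the first active term. If $T$ has no open edge, output $1$. Otherwise choose a maximal set of open edges of $T$ whose locations are at pairwise distance at least $3$. Call these edges {\em pivots}, and add their locations to $A$. If now $|A|\ge\ell$, the construction {\em fails}. If not, query the remaining edges in the boxes of radius $k+4$ around the new anchors.

If no branch fails, this tree decides $\T\uhr\varrho$. Indeed, if $T$ is inactive and not killed, then $T\uhr\varrho$ is inconsistent or disagrees with $\alpha$. If $T$ is active and has no open edge, then every edge of $T\uhr\varrho$ is a link by itself, so $T\uhr\varrho\subseteq\alpha$. It remains to bound the probability of failure.

If $e\in P(e')$, then the inner faces on $e'$ lie in the box of radius $1$ around $\loc(e)$. Also, every open edge has its location within distance $2$ of a new anchor. This gives two properties of a stage that adds anchors.
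\begin{enumerate}[(P1)]
\item Each new anchor is at distance at least $5$ from all earlier anchors.
\item Each unmarked face on an edge of $T\uhr\varrho$ lies in the box of radius $3$ around a new anchor. In particular, after the stage all faces on edges of $T\uhr\varrho$ are marked.
\end{enumerate}

The next lemma explains the definition of blocking.

\begin{la}\label{la:flip}
Fix a node $(A,\alpha)$, a $z$-assignment $y\supseteq\alpha$, and a term $T$ that is not killed. Put $U=T\uhr\varrho$ and suppose $z\in\main(U)$. Then $T$ is active if and only if $U\subseteq y+\delta W$ for some set $W$ of unmarked faces. In that case $W$ can be chosen among the faces on edges of $U$.
\end{la}

\begin{proof}
Suppose $U\subseteq y+\delta W$. Since $y+\delta W$ is a $z$-assignment, $U$ is consistent. The sum of $\delta W$ along a link is $W(f)+W(f')=0$, where $f,f'$ are its marked ends. So $T$ is not blocked.

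Conversely, let $T$ be active. By Lemma \ref{la:cons}(a) there is a $z$-assignment containing $U$, and we can write it as $y+\delta W_0$. Since $T$ is not blocked, $W_0$ takes the same value at the two ends of each link (with $W_0(\infty)=0$). Consider the subgraph of the dual formed by the edges of $U$. Any two marked faces in one of its components are joined by a chain of links, so $W_0$ is constant on the marked faces of that component. Add a constant on each component to make this value $0$, and put $0$ on all faces outside the subgraph. The resulting set $W$ has $\delta W=\delta W_0$ on $\dom U$.
\end{proof}

\subsection{The decoder}

Call a term {\em near} a vertex $z$ of $\Gamma^j$ if one of its edges has location within distance $k+1$ of $z$. This does not depend on $\varrho$. By Lemmas \ref{la:props}(a) and \ref{la:cons}(c),
\begin{equation}\label{eq:near}
 \text{if $T$ is neither killed nor near $z$, then } z\in\main(T\uhr\varrho).
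\end{equation}

Independently of $\varrho$, choose a uniform vertex $z$ of $\Gamma^j$ and a uniform $z$-assignment $y^*$. Put $x=\varrho(y^*)$.

An {\em advice string} of length $u$ has $u$ entries, divided into consecutive nonempty groups. Each entry consists of a position in $\{1,\dots,k\}$ and a subset of a $6\times6$ array of faces. There are at most $(2^{37}k)^u$ advice strings of length $u$. Given one, the decoder does the following for each group in turn.
\begin{enumerate}
\item Find the first term of $\T$ that is contained in $x$ and is not near $z$. Select its edges at the advised positions. Reject if this is impossible, if two selected locations are at distance less than $3$, or if a selected location is at distance less than $5$ from one selected for an earlier group.
\item Reject unless all selected edges are live.
\item Place each advised array in the box of radius $3$ around the corresponding location. Let $W$ be the set of inner faces so specified, and replace $x$ by $x+P\delta W$.
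\end{enumerate}
The decoder accepts if it never rejects.

\begin{la}\label{la:sound}
A fixed advice string of length $u$ is accepted with probability at most $4^{-tu}$.
\end{la}

\begin{proof}
Condition on $z$, on $\Omega_z$, and on the initial value of $x$. By Lemma \ref{la:props}(a) and (c), the law of $x$ given $z$ and all $\Omega_v$ depends only on $z$ and $\Omega_z$. So the $\Omega_v$ with $v\ne z$ remain independent with their original distributions.

Reveal these variables as the decoder needs them. Step 1 needs none, and Steps 2 and 3 need only those in the boxes of radius $3$ around the selected locations. When Step 2 is reached, the boxes of radius $1$ around the newly selected locations are pairwise disjoint. They are also disjoint from all previously revealed boxes, and they do not contain $z$. By Lemma \ref{la:props}(b), a group with $u'$ entries passes Step 2 with conditional probability at most $4^{-tu'}$. Multiply over the groups.
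\end{proof}

\begin{la}\label{la:complete}
Fix $\varrho$, and suppose some branch of the canonical tree fails with $u$ anchors. With probability at least $2^{-100u-1}$ over $z$ and $y^*$, some advice string of length $u$ is accepted.
\end{la}

\begin{proof}
Let the branch have $r\le\ell$ stages, with terms $T_1,\dots,T_r$ and anchor sets $\emptyset=A_0\subset\dots\subset A_r$. Let $\alpha$ be the consistent assignment held at the start of stage $r$. The vertices outside $\main(\alpha)$ occupy at most $242k^2\ell\le n'/4$ rows. At most $\ell k(2k+3)^2\le n'^2/4$ vertices have some $T_c$ near them. So with probability at least $1/2$, we have $z\in\main(\alpha)$ and no $T_c$ is near $z$. Fix such a $z$, and fix a $z$-assignment $y\supseteq\alpha$.

By \eqref{eq:near}, Lemma \ref{la:flip} and (P2), for each $c\le r$ there is a set $W_c\subseteq Q(A_c)\setminus Q(A_{c-1})$ with $T_c\uhr\varrho\subseteq y+\delta W_c$. Moreover, $W_c$ lies in the boxes of radius $3$ around the anchors added in stage $c$. The sets $W_c$ are disjoint. With probability $2^{-|Q(A_r)|}\ge2^{-100u}$,
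\[
 y^*=y+\delta(W_1\cup\dots\cup W_r\cup W')
\]
for some set $W'$ of inner faces disjoint from $Q(A_r)$. Assume this, and put
\[
 y_c=y+\delta(W_c\cup\dots\cup W_r\cup W').
\]

We claim that $T_c$ is the first term contained in $\varrho(y_c)$ that is not near $z$. The assignment $y_c$ differs from $y+\delta W_c$ only by faces outside $Q(A_c)$. By (P2), none of these lies on an edge of $T_c\uhr\varrho$, so $T_c\subseteq\varrho(y_c)$. Next, $y_c$ differs from $y$ only by faces that are unmarked at the start of stage $c$. By \eqref{eq:near} and Lemma \ref{la:flip}, any term contained in $\varrho(y_c)$ and not near $z$ is active in stage $c$, and so does not precede $T_c$. This proves the claim.

Let group $c$ of the advice list the pivots of stage $c$ and describe $W_c$. The decoder starts with $x=\varrho(y_1)$. When it holds $\varrho(y_c)$, it finds $T_c$ and selects its pivots. These pass Step 1 by their choice and (P1), and they are live. Step 3 then produces $\varrho(y_c)+P\delta W_c=\varrho(y_{c+1})$. So the decoder accepts.
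\end{proof}

\begin{proof}[Proof of Lemma \ref{la:boxes}]
Let $\eta=2^{137}k4^{-t}$. We may assume $\eta\le1/4$. Let $\pi_u$ be the probability that some branch fails with exactly $u$ anchors. Lemmas \ref{la:sound} and \ref{la:complete} and a union bound over advice strings give
\[
 2^{-100u-1}\pi_u\le(2^{37}k)^u\,4^{-tu}.
\]
Hence the construction fails with probability at most $\sum_{u\ge\ell}2\eta^u\le(4\eta)^\ell$.
\end{proof}

\section{A random process associated with a refutation}\label{sec:process}

We now view the index $j$ as time and adapt the stopping times of \cite{Rossman}. Fix an integer $h\ge1$, which will cap the depth of all trees, and assume $m\ge3\cdot10^6h^3$. Suppose that each atom $\Phi$ is interpreted as a function of at most four edges of $\Gamma^0$. Let $\T(\Phi)$ be the set of assignments to those edges that make it true. For the constant $0$ this set is empty.

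\begin{df}\label{df:main}
By induction on depth, we attach to each gate $\Phi$ two times $\mb p(\Phi)\le\mb q(\Phi)$ and a DNF $\T(\Phi)$ on $\Gamma^{\mb p(\Phi)}$. For $j\ge\mb q(\Phi)$ we also attach a number $\D_j(\Phi)$ and possibly a tree $\tau_j(\Phi)$.
\begin{itemize}
\item If $\Phi$ is an atom, then $\mb p(\Phi)=\mb q(\Phi)=0$.
\item If $\Phi$ is a disjunction and $\Psi$ ranges over its children, then
\[
 \mb p(\Phi)=\max_\Psi\mb q(\Psi),\qquad
 \mb k(\Phi)=\max\{1,\,\max_\Psi\D_{\mb p(\Phi)}(\Psi)\},\qquad
 \mb q(\Phi)=\mb p(\Phi)+t(36\,\mb k(\Phi)).
\]
The terms of $\T(\Phi)$ are the branches of $\tau_{\mb p(\Phi)}(\Psi)$ labeled $1$, for $\Psi\in\dis(\Phi)$, and those labeled $0$, for $\neg\Psi\in\dis(\Phi)$. Undefined trees contribute no terms.
\item For every gate $\Phi$ and $\mb q(\Phi)\le j\le J$, put $\T_j(\Phi)=\T(\Phi)\uhr\varrho_{\mb p(\Phi),j}$. If $\D(\T_j(\Phi))\le h$, then $\D_j(\Phi)$ is this number, and $\tau_j(\Phi)$ is the first tree of least depth that decides $\T_j(\Phi)$. If not, we say that $\Phi$ {\em overflows}. In that case, and also for $j>J$, the tree $\tau_j(\Phi)$ is undefined and $\D_j(\Phi)=0$.
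\end{itemize}
\end{df}

A disjunction thus waits until all its children have switched. At that time it is a DNF of width at most $36\,\mb k(\Phi)\le36h$, and it waits just long enough for Lemma \ref{la:switch} to apply to that width. An atom always has $\D_j\le1$ and never overflows.

\begin{la}\label{la:markov}
Let $\Phi$ be a disjunction. Condition on $\mb p(\Phi)=i$ and on $\varrho_1,\dots,\varrho_{\min\{i,J\}}$. Then $\mb q(\Phi)$ is determined, and for all integers $s\ge0$ and $\ell\ge1$,
\[
 \Prob\big[\,\D_{\mb q(\Phi)+s}(\Phi)\ge\ell\,\big]\le4^{-(s+1)\ell},
 \qquad\qquad
 \Prob[\,\Phi\text{ overflows}\,]\le4^{-h}.
\]
\end{la}

\begin{proof}
We check by induction on depth that the first $\min\{i,J\}$ restrictions determine whether $\mb p(\Phi)=i$ and, if so, determine $\mb q(\Phi)$ and $\T(\Phi)$. For each child $\Psi$ we have $\mb p(\Psi)\le\mb q(\Psi)$. So these restrictions determine whether $\mb q(\Psi)\le i$ and, if so, determine $\mb q(\Psi)$, $\D_i(\Psi)$ and $\tau_i(\Psi)$. This completes the induction.

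The conditioning therefore fixes $\T(\Phi)$ and does not affect the later restrictions. Since $m\ge1000(36h)^2(h+1)$, Lemma \ref{la:switch} applies with $k=36\,\mb k(\Phi)$ whenever $\ell\le h+1$ and $\mb q(\Phi)+s\le J$. This gives the first bound, whose left side vanishes in the remaining cases. It also bounds the probability of overflow by $\sum_{s\ge0}4^{-(s+1)(h+1)}\le4^{-h}$.
\end{proof}

\section{Tail bound on the stopping time}\label{sec:tail}

Let $\lambda=16^{1/3}$. Since $16^{t(k)}\le5\cdot16^{73}k^3$, there is an absolute constant $K\ge1$ with $\lambda^{t(k)}\le Kk$ for all $k$. Put $C=144K$. The following is the counterpart of the technical main theorem of \cite{Rossman}.

\begin{thm}\label{thm:tail}
For $d\ge1$, every gate $\Phi$ of depth at most $d$, and every $j\ge0$,
\[
 \Prob[\,\mb q(\Phi)>j\,]\le|\Phi|\exp\Big(d-\frac{d\,\lambda^{j/d}}{\mr eC}\Big).
\]
\end{thm}

The induction is shorter for moments than for tails, so we prove the theorem in the following form.

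\begin{restC}
For $d\ge0$, every gate $\Phi$ of depth at most $d$, and every integer $\theta\ge1$,
\[
 \Ex\big[\lambda^{\theta\,\mb q(\Phi)}\big]\le|\Phi|\,(C\theta)^{\theta d}.
\]
\end{restC}

To recover the tail bound, take $\theta=\lfloor\lambda^{j/d}/\mr eC\rfloor$. Markov's inequality gives $\Prob[\mb q(\Phi)>j]\le|\Phi|\mr e^{-\theta d}$, and this also holds trivially if $\theta=0$.

\begin{proof}
The statement is clear for atoms. Let $\Phi$ be a disjunction, and assume the statement with $d-1$ for its children. For a child $\Psi$, define
\[
 Y(\Psi)=\theta^\theta+\sum_{s\ge0}\lambda^{s\theta}\,\D_{\mb q(\Psi)+s}(\Psi)^\theta\cdot\mb 1\big[\D_{\mb q(\Psi)+s}(\Psi)>\theta\big].
\]
We claim that
\begin{equation}\label{eq:point}
 \big(\mb k(\Phi)\,\lambda^{\mb p(\Phi)}\big)^\theta\le\sum_\Psi\lambda^{\theta\,\mb q(\Psi)}\,Y(\Psi).
\end{equation}
If $\mb k(\Phi)\le\theta$, use a child with $\mb q(\Psi)=\mb p(\Phi)$ and the summand $\theta^\theta$. If $\mb k(\Phi)>\theta$, use a child with $\D_{\mb p(\Phi)}(\Psi)=\mb k(\Phi)$ and the summand with $s=\mb p(\Phi)-\mb q(\Psi)$. This proves \eqref{eq:point}.

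If $\Psi$ is an atom, then $Y(\Psi)=\theta^\theta$. If $\Psi$ is a disjunction, then under the conditioning of Lemma \ref{la:markov}, which fixes $\mb q(\Psi)$, the expectation of $Y(\Psi)$ is at most
\[
 \theta^\theta+\sum_{s\ge0}\sum_{\ell>\theta}\lambda^{s\theta}\ell^\theta4^{-(s+1)\ell}
 \le\theta^\theta+\sum_{s\ge0}\Big(\frac\lambda4\Big)^{s\theta}\sum_{\ell\ge1}\ell^\theta4^{-\ell}
 \le4\theta^\theta.
\]
The last step uses $\lambda/4<2/3$, $\ell^\theta\le\theta^\theta\mr e^{\ell-\theta}$ and $\sum_{\ell\ge1}(\mr e/4)^\ell<\mr e$. Finally, $\lambda^{\mb q(\Phi)}\le36K\,\mb k(\Phi)\lambda^{\mb p(\Phi)}$, so \eqref{eq:point} and the induction hypothesis give
\[
 \Ex\big[\lambda^{\theta\,\mb q(\Phi)}\big]
 \le(36K)^\theta\cdot4\theta^\theta\sum_\Psi\Ex\big[\lambda^{\theta\,\mb q(\Psi)}\big]
 \le(C\theta)^\theta\sum_\Psi|\Psi|\,(C\theta)^{\theta(d-1)}
 \le|\Phi|\,(C\theta)^{\theta d}.\qedhere
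\]
\end{proof}

\section{Tseitin formulas}\label{sec:tseitin}

Suppose that $\Gamma^0$ is a minor of $G$. We first interpret the variables of $\Ts(G)$ on $\Gamma^0$, in the spirit of \cite{GIRS}. Since $G$ is connected, we may assume that the branch sets $V_v$, for $v\in V(\Gamma^0)$, partition $V(G)$. Let $\chi_0(v)$ be the total charge of $V_v$.

For each grid edge $e=vv'$, interpret one edge of $G$ between $V_v$ and $V_{v'}$ as the variable of $e$. Choose a rooted spanning tree of each $V_v$. Interpret every variable that is neither one of these connecting edges nor a tree edge as $0$. Working from the leaves up, interpret each tree edge so that the equation at its lower endpoint holds identically. The equation at the root of $V_v$ then becomes the grid equation at $v$. Thus:
\begin{enumerate}[(I)]
\item For each clause of $\Ts(G)$ there is a vertex $v$ of $\Gamma^0$ such that the variables of the clause are functions of the edges at $v$, and the clause holds whenever the equation at $v$ holds.
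\end{enumerate}

Let $c_0\ge1$ bound the number of subformulas in any rule scheme. Put $w=36h$, and assume from now on that also $m>(c_0+2)w$. The next lemma is a variant of the evaluation argument of \cite{KPW,UF}. We give the proof because our gates use trees from different times.

\begin{la}\label{la:eval}
Let $\Pi$ be a refutation of $\Ts(G)$. For every outcome of $\varrho_1,\dots,\varrho_J$, some gate $\Phi$ occurring in $\Pi$ overflows or has $\mb q(\Phi)>J$.
\end{la}

\begin{proof}
Suppose not. Then all trees $\tau_j(\Phi)$ with $\mb q(\Phi)\le j\le J$ are defined, and all trees and terms have depth or size at most $w$.

Let $\alpha$ be a consistent assignment on $\Gamma^J$ and let $\Phi$ be a gate of $\Pi$. Say that $\alpha$ {\em forces} $\Phi=1$ if it contains a term of $\T_J(\Phi)$. Say that it forces $\Phi=0$ if $\alpha\cup T$ is inconsistent for all $T\in\T_J(\Phi)$. Extend this to all subformulas of $\Pi$ by letting negation exchange the two values.

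No $\alpha$ forces both values, and forced values persist under consistent extension. Each consistent branch of a tree deciding $\T_J(\Phi)$ forces its label. By Lemma \ref{la:cons}(b), if $|\alpha|+w<m$, then we can add at most $w$ edges to $\alpha$, keeping it consistent, so that it contains a branch of any given tree of depth at most $w$.

\medskip\noindent{\em Claim.} If $|\alpha|+w<m$ and $\alpha$ forces a value for a subformula $\Phi$ of $\Pi$, then this value is $1$ if and only if $\alpha$ forces $\Theta=1$ for some $\Theta\in\dis(\Phi)$.

\medskip\noindent{\em Proof of claim.} After removing double negations, we may assume that $\Phi$ is a disjunction, as otherwise $\dis(\Phi)=\{\Phi\}$. For a disjunct $\Theta\in\{\Psi,\neg\Psi\}$ with $\Psi$ a child, let $\sigma_\Theta=\tau_{\mb p(\Phi)}(\Psi)\uhr\varrho_{\mb p(\Phi),J}$. By Lemma \ref{la:restrict}, this tree decides $\T_J(\Psi)$. The terms of $\T_J(\Phi)$ are exactly the branches of the trees $\sigma_\Theta$ whose labels make $\Theta$ true. So if $\alpha$ forces $\Phi=1$, then it contains such a branch and forces $\Theta=1$.

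Conversely, let $\alpha$ force $\Theta=1$. Extend $\alpha$ consistently so that it contains a branch of $\sigma_\Theta$. The label of this branch must make $\Theta$ true, so the extension forces $\Phi=1$. Hence $\alpha$ does not force $\Phi=0$. This proves the claim.

\medskip
It follows that if such an $\alpha$ forces values for $\Phi$, $\Psi$ and $\Phi\vee\Psi$, then these values obey the truth table of $\vee$.

Call a line {\em false} if some consistent $\alpha$ with $|\alpha|\le w$ forces it to be $0$. The last line is false, as witnessed by the empty assignment. Consider the first false line, with witness $\alpha$.

Suppose this line is inferred by a rule. Extend $\alpha$ to a consistent $\alpha'$ that contains a branch of the tree $\tau_J$ for the gate underlying each instantiated subformula of the rule scheme. Then $|\alpha'|\le(c_0+1)w$. The values forced by $\alpha'$ obey the truth tables, and the rule is sound, so $\alpha'$ forces some premise to be $0$. The branch for that premise has size at most $w$ and forces the same value. So an earlier line is false, a contradiction.

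Suppose instead that the line is a clause, and let $v$ be as in (I). Write $\varrho=\varrho_{0,J}$. Extend $\alpha$ to a consistent $\alpha'$ that assigns the at most four edges of $\Gamma^J$ whose paths contain an edge at $v$. Choose $z\in\main(\alpha')$ with $\iota(z)\ne v$, and a $z$-assignment $y\supseteq\alpha'$. Then $\varrho(y)$ satisfies the equation at $v$, and so it satisfies a literal of the clause. Since $\alpha'$ determines $\varrho(y)$ on all edges at $v$, it forces this literal to be $1$. But $\alpha'$ forces the clause to be $0$, contrary to the claim.
\end{proof}

\begin{restA}
If $G$ has the $n\times n$ grid as a minor, then depth $d$ refutations of $\Ts(G)$ have size $\exp(\Omega(d(n^{1/(3d+3)}-1)))$.
\end{restA}

\begin{proof}
Let $\Pi$ be a refutation of depth $d$ and size $S$, where $n\ge2$. Since $z$-assignments exist for every $z$, the refutation uses a clause from every vertex of $G$. So $S\ge n^2$. Put $h=\lceil\log S\rceil$ and $m=\mu h^3$, where $\mu$ is an integer constant large enough for our two assumptions on $m$. We show that
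\begin{equation}\label{eq:final}
 n\le16m\Big(\mr eC\Big(1+\frac{\ln(2S^2)}d\Big)\Big)^{3d}.
\end{equation}

This is clear if $n<m$. Otherwise let $J=\lfloor\log_{16}(n/m)\rfloor$, so that $\Gamma^0$ is a minor of $G$. At most $S$ gates $\Phi$ occur in $\Pi$, each with $|\Phi|\le S$. By Lemma \ref{la:markov}, the probability that one of them overflows is at most $S4^{-h}\le1/2$. Lemma \ref{la:eval} and Theorem \ref{thm:tail} now give
\[
 \frac12\le S^2\exp\Big(d-\frac{d\,\lambda^{J/d}}{\mr eC}\Big).
\]
Since $n\le16m\cdot\lambda^{3J}$, this proves \eqref{eq:final}.

We have $h=O(2^d(1+\frac1d\ln S))$. So \eqref{eq:final} shows that $N=n^{1/(3d+3)}$ satisfies $N\le C'(1+\frac1d\ln S)$ for a constant $C'$. If $N\ge2C'$, then $\ln S\ge dN/2C'$. If $N<2C'$, then $d(N-1)\le dN\ln N\le C'\ln n\le C'\ln S$. In both cases $\ln S=\Omega(d(N-1))$.
\end{proof}

\begin{restB}
Depth $d$ refutations of $\Ts(G)$ have size $\exp(\Omega(d(\tw(G)^{1/(66d)}-1)))$.
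\end{restB}

\begin{proof}
Chuzhoy and Tan \cite{CT} show that, for some function $f(n)=O(n^9\,\mr{polylog}\,n)$, every graph of treewidth at least $f(n)$ has the $n\times n$ grid as a minor. So if $\tw(G)$ exceeds a constant, Theorem \ref{thm:grid} applies with $n\ge\tw(G)^{1/11}$, and $3d+3\le6d$. For bounded treewidth, the quantity $d(\tw(G)^{1/(66d)}-1)$ is bounded and there is nothing to prove.
\end{proof}

Together with Fact \ref{fact:upper} for $g=\lfloor\log M\rfloor$, this gives:

\begin{cor}
For connected $n$-vertex graphs of bounded degree and treewidth $n^{\Omega(1)}$, the least depth at which $\Ts(G)$ has polynomial-size refutations is $\Theta(\log n)$.
\end{cor}

In particular, $3$-regular expanders give $3$-CNFs of linear size with this property.

\section{Formulas vs.\ circuits as proof lines}\label{sec:vs}

\begin{proof}[Proof of Fact \ref{fact:upper}]
Place the edges of $G$ at the leaves of a tree of height $g$ and fan-out at most $b$. For a set $F$ of edges and a node $u$, define a formula $\pi_u(F)$ as follows. At a leaf $e$ it is $x_e$ if $e\in F$, and $0$ otherwise. At an inner node it is the canonical DNF for parity, applied to the formulas at the children. It has depth $O(g)$ and size $2^{O(gb)}$.

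If $F'=F\mathbin\triangle\{e\}$, then $\pi_u(F)$ and $\pi_u(F')$ are identical unless $u$ is an ancestor of $e$. We derive $\pi_u(F')\leftrightarrow(\pi_u(F)\oplus x_e)$ for these ancestors from the bottom up. Each step is a substitution instance of a constant-depth tautology of size $2^{O(b)}$ in $b+O(1)$ variables. By case analysis, such a tautology has a constant-depth proof of size $2^{O(b)}$. In the same way we derive $\neg\pi_{\mr{root}}(\emptyset)$.

Order the vertices of $G$, and let $F_i$ be the set of edges leaving the first $i$ of them. The sets $F_{i-1}$ and $F_i$ differ exactly in the edges at vertex $i$. From the equivalences above and the clauses of that vertex, we derive inductively that $\pi_{\mr{root}}(F_i)$ equals the total charge of the first $i$ vertices. The last $F_i$ is empty and the total charge is odd, which is a contradiction.

There are $M^{O(1)}2^{O(b)}$ lines. Each is obtained by substituting formulas $\pi_u(F)$, for $O(M)$ different sets $F$ in all, into a constant-depth formula of size $2^{O(b)}$. The stated bounds follow.
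\end{proof}

Counting distinct subformulas amounts to letting the lines be circuits. Taking $g=\lceil\log M/\log\log M\rceil$ in Fact \ref{fact:upper} and comparing with Theorem \ref{thm:grid}, we obtain a separation.

\begin{cor}\label{cor:sep}
There is a constant $c$ such that, whenever $c\log n/\log\log n\le d=o(\log n)$, the Tseitin formula on the $n\times n$ grid has depth $d$ refutations with $n^{O(1)}$ distinct subformulas, but has no depth $d$ refutations of size $n^{O(1)}$.
\end{cor}

As observed in \cite{PRT}, the earlier lower bounds are really bounds on the number of distinct subformulas. Corollary \ref{cor:sep} shows that no argument of that kind can pass depth $O(\log n/\log\log n)$ for Tseitin formulas. Our proof uses the tree structure of the lines at exactly one point, the inequality $\sum_\Psi|\Psi|\le|\Phi|$ in \S\ref{sec:tail}.

We leave three questions open. The first is whether the exponent $1/(3d+3)$ can be improved to match that of Theorem \ref{thm:hr} without a logarithmic loss. The second is whether the tradeoffs of \cite{PRT,HR} between the number and the size of lines extend to depth $o(\log n)$; this seems to call for an analogue of the criticality bound of \cite{HMS}. The third is whether the pigeonhole principle, which is known to need depth $\Omega(\log n/\log\log n)$ \cite{HastadPHP}, also needs depth $\Omega(\log n)$.

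\begin{thebibliography}{99}

\bibitem{Ajtai}
M.~Ajtai. The complexity of the pigeonhole principle. {\em Combinatorica}, 14(4):417--433, 1994.

\bibitem{BenSasson}
E.~Ben-Sasson. Hard examples for the bounded depth Frege proof system. {\em Computational Complexity}, 11:109--136, 2002.

\bibitem{CT}
J.~Chuzhoy and Z.~Tan. Towards tight(er) bounds for the excluded grid theorem. {\em Journal of Combinatorial Theory, Series B}, 146:219--265, 2021.

\bibitem{GIRS}
N.~Galesi, D.~Itsykson, A.~Riazanov, and A.~Sofronova. Bounded-depth Frege complexity of Tseitin formulas for all graphs. In {\em MFCS}, LIPIcs 138, 49:1--49:15, 2019.

\bibitem{HMS}
P.~Harsha, T.~Molli, and A.~Shankar. Criticality of $\mathsf{AC}^0$ formulae. In {\em CCC}, 2023. arXiv:2212.08397.

\bibitem{Hastad}
J.~H{\aa}stad. On small-depth Frege proofs for Tseitin for grids. {\em Journal of the ACM}, 68(1), 2021. Preliminary version in FOCS 2017.

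\bibitem{HastadPHP}
J.~H{\aa}stad. On small-depth Frege proofs for PHP. {\em TheoretiCS}, article 27, 2025.

\bibitem{HR}
J.~H{\aa}stad and K.~Risse. On bounded depth proofs for Tseitin formulas on the grid; revisited. {\em SIAM Journal on Computing}, 2025. arXiv:2209.05839.

\bibitem{Kelley}
Z.~Kelley. An improved derandomization of the switching lemma. In {\em STOC}, 2021.

\bibitem{Krajicek}
J.~Kraj\'{\i}\v{c}ek. {\em Bounded Arithmetic, Propositional Logic, and Complexity Theory}. Cambridge University Press, 1995.

\bibitem{KPW}
J.~Kraj\'{\i}\v{c}ek, P.~Pudl\'ak, and A.~Woods. An exponential lower bound to the size of bounded depth Frege proofs of the pigeonhole principle. {\em Random Structures and Algorithms}, 7(1):15--39, 1995.

\bibitem{Lyu}
X.~Lyu. Improved pseudorandom generators for $\mathsf{AC}^0$ circuits. In {\em CCC}, 2022. arXiv:2301.10102.

\bibitem{PBI}
T.~Pitassi, P.~Beame, and R.~Impagliazzo. Exponential lower bounds for the pigeonhole principle. {\em Computational Complexity}, 3:97--140, 1993.

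\bibitem{PRT}
T.~Pitassi, P.~Ramakrishnan, and L.-Y.~Tan. Tradeoffs for small-depth Frege proofs. In {\em FOCS 2021}, pages 445--456.

\bibitem{PRST}
T.~Pitassi, B.~Rossman, R.~Servedio, and L.-Y.~Tan. Poly-logarithmic Frege depth lower bounds via an expander switching lemma. In {\em STOC}, pages 644--657, 2016.

\bibitem{Razborov}
A.~Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In {\em Feasible Mathematics II}, pages 344--386. Birkh\"auser, 1995.

\bibitem{Rossman}
B.~Rossman. The average sensitivity of bounded-depth formulas. In {\em FOCS}, 2015. Journal version in {\em Computational Complexity}, 27, 2018.

\bibitem{Urquhart}
A.~Urquhart. Hard examples for resolution. {\em Journal of the ACM}, 34(1):209--219, 1987.

\bibitem{UF}
A.~Urquhart and X.~Fu. Simplified lower bounds for propositional proofs. {\em Notre Dame Journal of Formal Logic}, 37(4):523--544, 1996.

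\end{thebibliography}
\end{document}
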